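# Rationality of matrix invariants of composite size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z_n$ be the field of invariants of two $n\times n$ matrices under simultaneous conjugation. We prove that, if $8\nmid n$, then $Z_n$ is purely transcendental over the compositum of the fields $Z_q$, where $q$ runs through the maximal prime powers dividing $n$. We deduce that $Z_n$ is rational, over every field, for fifteen new values of $n$, beginning with $n=6$.

## 1. Introduction

Let $F$ be any field, and put
$$Z_n=F(M_n\times M_n)^{\mathrm{PGL}_n}.$$
This is the center of the generic division algebra of degree $n$. It has transcendence degree $n^2+1$. Procesi asked in 1967 whether it is rational over $F$.

**Previous results.**

- $Z_n$ is rational for $n=2$ (Procesi [Pr]), for $n=3,4$ (Formanek [Fo]), and for $n=5$ (Belmans [Bel], December 2026).
- $Z_5$ and $Z_7$ are stably rational (Bessenrodt–Le Bruyn [BL]; see also Beneish [Ben]).
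- For coprime $a,b$, the field $Z_{ab}$ is *stably* isomorphic to $Z_a\cdot Z_b:=\operatorname{Frac}(Z_a\otimes_FZ_b)$ (Katsylo [Ka], Schofield [S1], Saltman [Sa]). Hence $Z_n$ is stably rational for $n\mid420$.

To our knowledge, rationality was not known for any $n\ge6$.

**New results.** Write $K^{(m)}=K(t_1,\dots,t_m)$. We call a field *rational over $K$* if it is isomorphic to some $K^{(m)}$, over $F$ or over a larger base field evident from the context.

**Theorem A.** *Let $n=q_1\cdots q_s$, where the $q_i$ are powers of distinct primes. If $8\nmid n$, then $Z_n$ is rational over $Z_{q_1}\cdots Z_{q_s}$.*

**Theorem B.** *Over every field $F$, the field $Z_n$ is rational for*
$$n=6,\ 10,\ 12,\ 15,\ 20,\ 30,\ 35,\ 42,\ 60,\ 70,\ 84,\ 105,\ 140,\ 210,\ 420.$$

Among the divisors of $420$, this leaves $7,14,21,28$, which we do not settle. For the multiples of $5$ and $7$ in Theorem B we use an effective version of [BL].

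**Theorem C.** *The fields $Z_5^{(75)}$ and $Z_7^{(1086)}$ are rational over $F$.*

The assertion about $Z_5$ is weaker than Belmans's theorem. Its short proof makes Theorem B independent of [Bel].

Theorem B has the following consequences over $\mathbb C$, for each listed $n$.

- The moduli space of representations of a quiver is rational if the dimension vector is a Schur root with greatest common divisor $n$. Indeed, it is birational to a space of tuples of $n\times n$ matrices modulo conjugation [S2, Theorem 6.3].
- The universal Picard variety of degree $g-1$ over the space of smooth plane curves of degree $n$ and genus $g$ is rational. Its function field is $Z_n$ [VdB].

**Method.** We borrow the approach of Hassett–Tschinkel–Zhang [HTZ], who build on Florence–Reichstein [FR], to Galois twists of moduli spaces of points. By the Gelfand–MacPherson correspondence, such a space is a quotient both of a Weil restriction of projective space by $\mathrm{PGL}_d$ and of a Grassmannian by a nonsplit torus. It carries a Brauer class, split by the étale algebra of the points. When that class vanishes, twisted fibrations become Weil restrictions of rational varieties.

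We use configurations of $n$ points in $\mathbb P^{d-1}$ with $d\mid n$, and let their Brauer class carry the $d$-part of the generic division algebra. Lemma 2.2 exchanges free variables *already present* in $Z_n$ for such a configuration. For even $n$, the first exchange frees enough variables to make a second. When $4\mid n$ we also need a Lagrangian variant of the correspondence (Proposition 3.2).

## 2. The exchange lemma

Varieties are geometrically integral, quotients are taken birationally, and cohomology is fppf. An action is *generically free* if the stabilizer scheme is trivial on a dense open set. The quotient map is then generically a torsor.

We use Hilbert's Theorem 90 and the *no-name lemma*: if $G$ acts generically freely on $V$ and linearly on $W$, then $F(V\times W)^G$ is rational over $F(V)^G$. We also use that the Weil restriction of a rational variety along a separable extension is rational.

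### Severi–Brauer varieties

Let $\eta_1,\dots,\eta_r\in\operatorname{Br}K$, and let $P_i$ be the Severi–Brauer variety of the division algebra of class $\eta_i$. For $m\ge\sum\dim P_i$, put
$$K[\eta_1,\dots,\eta_r]_m=K(P_1\times\dots\times P_r)^{(m-\sum\dim P_i)}.$$
Every Severi–Brauer variety of class $\eta_i$ is birational to the product of $P_i$ and a projective space [Ro]. So we may use any Severi–Brauer varieties of these classes in the definition, provided their total dimension is at most $m$. In particular, the construction commutes with extension of $K$.

**Lemma 2.1.** *Suppose that $\eta_1,\dots,\eta_r$ and $\theta_1,\dots,\theta_s$ generate the same subgroup of $\operatorname{Br}K$, and that*
$$m\ge\sum(\operatorname{ind}\eta_i-1)+\sum(\operatorname{ind}\theta_j-1).$$
*Then $K[\eta_1,\dots,\eta_r]_m\cong K[\theta_1,\dots,\theta_s]_m$.*

*Proof.* Each family splits over the function field of the other. So both fields are isomorphic to $K[\eta_1,\dots,\eta_r,\theta_1,\dots,\theta_s]_m$. ∎

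### Twisting

Fix $n\ge5$. For a variety $V$ with a faithful $\mathfrak S_n$-action, write
$$\langle V\rangle=F(V)^{\mathfrak S_n}.$$
Every extension $K$ of $\langle V\rangle$ carries an $\mathfrak S_n$-torsor, and hence an étale algebra $E/K$ of degree $n$. **An $\mathfrak S_n$-variety considered over such a field $K$ is always twisted by this torsor.** Thus $\langle V\times V'\rangle$ is the function field of $V'$ over $\langle V\rangle$.

Let $\Delta=\mathbb G_m^n$ and $T=\Delta/\mathbb G_m$. Over $K$ we have $\Delta=R_{E/K}\mathbb G_m$ and
$$H^1(K,T)=\operatorname{Br}(E/K):=\ker(\operatorname{Br}K\to\operatorname{Br}E).$$
Since $T$ is open in $\mathbb P(E)$, a $T$-torsor is open in a Severi–Brauer variety. We choose signs so that
$$\text{a $T$-torsor of class $\eta$ has function field }K[\eta]_{n-1}.\tag{1}$$

Every $\eta\in\operatorname{Br}(E/K)$ has index dividing $n$. If $d\mid n$ and $\gcd(d,n/d)=1$, let $\eta_d$ denote its $d$-torsion component. The index of $\eta_d$ divides $d$. For a class of odd order, $\frac12\eta$ denotes its half in the cyclic group it generates.

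### Configurations

For $1\le d<n$, let
$$Y_d=(\mathbb P^{d-1})^n/\mathrm{PGL}_d,\qquad \dim Y_d=n(d-1)-(d^2-1).$$
Suppose that a faithful $\mathfrak S_n$-variety $V$ dominates $Y_d$ equivariantly. The $\mathrm{PGL}_d$-torsor over $Y_d$ descends to $\langle V\rangle$, and gives a Severi–Brauer variety $\mathcal P_d$ of dimension $d-1$. The marked points give an $E$-point of $\mathcal P_d$. Its class $\delta_d$ therefore lies in $\operatorname{Br}(E/\langle V\rangle)$.

**Lemma 2.2 (exchange).** *Let $V$ be a faithful $\mathfrak S_n$-variety, and let $\eta\in\operatorname{Br}(E/\langle V\rangle)$ have index dividing $d$. Then, over $\langle V\rangle$,*
$$\langle V\rangle^{(n(d-1))}\cong\langle V\times Y_d\rangle[\eta-\delta_d]_{d^2-1}.$$

*Proof.* Put $K=\langle V\rangle$, and let $P$ be a Severi–Brauer variety of class $\eta$ and dimension $d-1$. Since $P_E\cong\mathbb P^{d-1}_E$, the variety $R_{E/K}P_E$ is rational of dimension $n(d-1)$.

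This variety is the twist of $P^n$ by the $\mathfrak S_n$-torsor. Taking the projective equivalence class of a configuration maps it dominantly to $Y_d$ over $K$. The generic fiber is $\operatorname{Isom}(\mathcal P_d,P)$. Twisting the inclusion $\mathrm{PGL}_d\subset\mathbb P(M_d)$ on both sides makes this fiber an open subset of a Severi–Brauer variety of class $\pm(\eta-\delta_d)$. Both signs occur, because $\operatorname{Isom}(\mathcal P_d,P)\cong\operatorname{Isom}(P,\mathcal P_d)$. ∎

## 3. The tori attached to two matrices

Let $O$ be the torus with coordinates $z_{ij}$, for $i\ne j$ in $\{1,\dots,n\}$. It has the $\mathfrak S_n$-stable subtori
$$S=\{z_{ij}=z_{ji}\},\qquad B=\{z_{ij}z_{ji}=1\},\qquad H=\{z_{ij}=u_iv_j\}.$$
Embed $\Delta$ in $O$ by $z_{ij}=u_i$, and embed $T$ by $z_{ij}=t_i/t_j$. Then $H=\Delta\times T$ and $T\subset B$.

The homomorphism $\pi:O\to B$ given by $\pi(z)_{ij}=z_{ij}/z_{ji}$ is surjective with kernel $S$. It maps $H$ onto $T$, and restricts to squaring on $T$. Moreover,
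$$D:=H\cap S=\{z_{ij}=d_id_j\}\cong\Delta/\mu_2.$$
Put $X=O/H$, $\bar B=B/T$ and $\bar S=S/D$. We obtain an exact sequence
$$1\to\bar S\to X\xrightarrow{\ \pi\ }\bar B\to1.$$
Here $\dim\bar B=(n-1)(n-2)/2$. The group $\mathfrak S_n$ acts faithfully on $\bar B$, whose character lattice affords the irreducible representation $(n-2,1,1)$.

Diagonalizing the first matrix gives the Procesi–Formanek description $Z_n=\langle\mathbb A^{2n}\times O/T\rangle$. The factor $\mathbb A^{2n}$ records the eigenvalues of the first matrix and the diagonal of the second. Since $O/T\to X$ is a $\Delta$-torsor, Hilbert 90 gives (compare [Le])
$$Z_n\cong\langle X\rangle^{(3n)}.\tag{2}$$

Now work over any field $K$ with an $\mathfrak S_n$-torsor. The tori $O$, $S$ and $\Delta$ have permutation character lattices, so their $H^1$ vanishes. We have connecting homomorphisms
$$\alpha:X(K)\to H^1(K,H)=\operatorname{Br}(E/K),\qquad
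\beta:\bar B(K)\to H^1(K,T)=\operatorname{Br}(E/K).$$
The map $\alpha$ is surjective, and $\beta\circ\pi=2\alpha$. We also write $\alpha$ and $\beta$ for their values at the generic points.

**Lemma 3.1.** *Let $y\in\bar B(K)$ and $\delta\in\operatorname{Br}(E/K)$ satisfy $\beta(y)=2\delta$. Then there is $x\in X(K)$ with $\pi(x)=y$ and $\alpha(x)=\delta$.*

*Proof.* Choose $x_1$ with $\alpha(x_1)=\delta$. Then $\beta(y/\pi(x_1))=0$, so $y/\pi(x_1)$ lifts to $B(K)$. It lifts further to $O(K)$, since $H^1(K,S)=0$. Multiply $x_1$ by the image of this lift. ∎

Let $q$ be the largest power of $2$ dividing $n$. Let $\varepsilon$ be the value of $\alpha$ at the generic point of $\bar S$. Then $2\varepsilon=0$, so $\operatorname{ind}\varepsilon$ divides $q$.

**Proposition 3.2.** *The field $K(\bar S)[\varepsilon]_m$ is rational over $K$ in each of these cases:*

1. *$m\ge n-1$;*
2. *$n\ge8$ and $m\ge q-1$.*

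*Proof.* The $T$-torsor $O/\Delta\to X$ restricts over $\bar S$ to $S/\mathbb G_m\to\bar S$. The torus $S/\mathbb G_m$ is open in a projective space. Case 1 follows from (1).

For case 2, give $W=E\oplus E$ the symplectic form $\operatorname{Tr}(uv'-u'v)$. Let $\mathrm{LG}$ be its Lagrangian Grassmannian, with tautological bundle $\mathcal V$ of rank $n$. The group
$$\Gamma=(R_{E/K}\mathrm{SL}_2)/\mu_2$$
acts on $\mathrm{LG}$. A dense open subset of $\mathrm{LG}$ consists of the graphs of the self-adjoint maps $s:E\to E$. Over a splitting field, these are the symmetric matrices.

*Step 1: $\Gamma$ acts generically freely.* We may assume that $E$ is split. An element $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, with $a,b,c,d$ diagonal matrices, preserves the graph of $s$ exactly when
$$c+ds=sa+sbs.\tag{3}$$
This system is linear in $(a,b,c,d)$. By semicontinuity it suffices to find one $s$ for which all solutions have $b=c=0$ and $a=d$ scalar.

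Take the adjacency matrix of the $n$-cycle with the added chord $\{1,5\}$. As $n\ge8$, this graph has no triangles or quadrilaterals. If $i,j$ are distinct neighbors of $k$, the $(i,j)$ entry of (3) reads $b_k=0$. Thus $b=0$, and then $c=0$. The remaining equations say that $d_i=a_j$ whenever $i,j$ are adjacent. The graph is connected and contains a pentagon, so $a=d$ is scalar.

Put $K_0=K(\mathrm{LG})^\Gamma$. Let $\varepsilon_0\in H^2(K_0,\mu_2)\subset\operatorname{Br}K_0$ be the obstruction to lifting the generic $\Gamma$-torsor to $R_{E/K}\mathrm{SL}_2$. Since $\mu_2$ acts on $\mathcal V$ by its tautological character, $\mathbb P(\mathcal V)$ descends to a Severi–Brauer variety of class $\varepsilon_0$. Hence
$$\operatorname{ind}\varepsilon_0\mid q,\qquad K_0[\varepsilon_0]_{n-1}=K(\mathbb P(\mathcal V))^\Gamma.$$

*Step 2: $K_0[\varepsilon_0]_{n-1}$ is rational over $K$.* The variety $\mathbb P(\mathcal V)$ parametrizes a line contained in a Lagrangian. The line $\ell=K\cdot(0,1)$ has an open orbit in $\mathbb P(W)$. Its stabilizer in $R_{E/K}\mathrm{SL}_2$ consists of the matrices
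$$\begin{pmatrix}\lambda^{-1}&0\\c&\lambda\end{pmatrix},\qquad\lambda\in\mathbb G_m,\quad c\in E.$$
So we must divide the variety of Lagrangians containing $\ell$ by this stabilizer.

With $E_0=\ker\operatorname{Tr}$, we have $\ell^\perp/\ell=E_0\oplus E_0^*$. A general Lagrangian containing $\ell$ therefore corresponds to a symmetric bilinear form $\varphi$ on $E_0$. The stabilizer acts by
$$\varphi(u,u')\longmapsto\lambda^2\varphi(u,u')+\lambda\operatorname{Tr}(cuu').$$
The quotient is birationally the projectivization of a quotient vector space, so it is rational.

*Step 3: comparison with $\bar S$.* Let $\Gamma_0\subset\Gamma$ be the lower triangular subgroup. It acts by $s\mapsto dsd+cd$. Its unipotent radical translates the diagonal entries of $s$, and its diagonal torus acts on the other entries as $D$. Thus
$$K(\bar S)=K(\mathrm{LG})^{\Gamma_0}.$$
This is the function field over $K_0$ of the twist of $\Gamma/\Gamma_0=R_{E/K}\mathbb P^1$ by the generic $\Gamma$-torsor.

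Embed $S$ in $\mathrm{LG}$ as matrices with zero diagonal. This embedding is $D$-equivariant. So over $K(\bar S)$ the $\Gamma$-torsor is induced from the $D$-torsor $S\to\bar S$. Comparing the central extensions $\Delta\to D$ and $\Delta\to T$ shows that $\varepsilon_0$ pulls back to $\pm\varepsilon=\varepsilon$.

Over any field splitting $\varepsilon_0$, the $\Gamma$-torsor lifts to $R_{E/K}\mathrm{SL}_2$, and is therefore trivial. Over such a field, the twist of $R_{E/K}\mathbb P^1$ is rational of dimension $n$. For $m\ge q-1$ we conclude that
$$K(\bar S)[\varepsilon]_m\cong K_0[\varepsilon_0]_{m+n}.$$
This is rational by Step 2. ∎

## 4. From matrices to configurations

**Proposition 4.1.** *If $q\le4$, then $Z_n$ is rational over*
$$K':=\langle\bar B\times Y_q\rangle[\beta_q-2\delta_q]_{q-1}.$$

For odd $n$ this says that $Z_n$ is rational over $\langle\bar B\rangle$, which is due to Lorenz–Reichstein–Rowen–Saltman [LRRS]. The proof below includes that case.

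*Proof.* Put
$$K_1=\langle\bar B\times Y_q\rangle,\qquad K_2=\langle X\times Y_q\rangle,\qquad\eta=\alpha_q-\delta_q.$$
Since $n(q-1)\le3n$, equation (2) and Lemma 2.2 give
$$Z_n\cong K_2[\eta]_m,\qquad m=q^2-1+(4-q)n.$$

The class $2\eta=\beta_q-2\delta_q$ is defined over $K_1$. Both it and $\eta$ have index dividing $q$. Since $m\ge3(q-1)$, Lemma 2.1 gives $Z_n\cong K_2[2\eta,\eta]_m$.

Let $y\in\bar B(K_1)$ be the tautological point, and let $X_y=\pi^{-1}(y)$. Then $K_2=K_1(X_y)$, so
$$Z_n\cong K'(X_y)[\eta]_{m-q+1}.$$

Over $K'$, the class $\delta=\delta_q+\frac12\beta_{n/q}$ satisfies $2\delta=\beta(y)$. Over $K'(X_y)$ we have $\alpha-\delta=\eta$. By Lemma 3.1, there is $x\in X_y(K')$ with $\alpha(x)=\delta$. Translation by $x$ identifies $\bar S$ with $X_y$. Since $\alpha$ is a homomorphism, it identifies $\varepsilon$ with $\alpha-\delta$. Hence
$$Z_n\cong K'(\bar S)[\varepsilon]_{m-q+1}.$$

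For $q=1,2,4$, the subscript is $3n$, $2n+2$, $12$, respectively. Case 1 of Proposition 3.2 applies when $q\le2$. Case 2 applies when $q=4$, since then $n\ge12$. ∎

Now let $n=ab$, with $a,b\ge2$ coprime. The action of $\mathfrak S_n$ on $Y_a\times Y_b$ is faithful. Indeed, put $d=\min(a,b)$. A nontrivial kernel would contain a $3$-cycle. That cycle would be induced by a projective transformation of $\mathbb P^{d-1}$ fixing $n-3\ge d+1$ general points, which is impossible.

**Proposition 4.2.** *Suppose that $b$ is odd, and that $a$ is odd or belongs to $\{2,4\}$. Then $Z_n$ is rational over $\langle Y_a\times Y_b\rangle$.*

*Proof.* We have $n^2+1-\dim\bar B=n(n+3)/2$. Also, $(a-2)(b-2)\ge0$ gives
$$n(a-1)+n(b-1)\le n^2/2.\tag{4}$$
Put $\theta_b=\frac12\beta_b-\delta_b$. Put $\theta_a=\frac12\beta_a-\delta_a$ if $a$ is odd, and $\theta_a=\beta_a-2\delta_a$ if $a$ is even. Then
$$Z_n\cong\langle\bar B\times Y_a\rangle[\theta_a]_{m_1},\qquad m_1=\frac{n(n+3)}2-n(a-1)+a^2-1.$$
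For even $a$ this is Proposition 4.1. For odd $a$ it follows from Proposition 4.1 and Lemma 2.2, applied to $\frac12\beta_a$.

By (4), $m_1\ge(a-1)+n(b-1)$. So we can apply Lemma 2.2 to $\frac12\beta_b$. With $K=\langle Y_a\times Y_b\rangle$, this gives
$$Z_n\cong K(\bar B)[\theta_a,\theta_b]_{m_2},\qquad m_2=m_1-\dim Y_b\ge\frac{3n}2+a^2+b^2-2.$$

Put $\delta=\delta_a+\delta_b\in\operatorname{Br}(E/K)$. The classes $\theta_a,\theta_b$ generate the same subgroup as $\beta-2\delta$. Since $m_2\ge(a-1)+(b-1)+(n-1)$, Lemma 2.1 yields
$$Z_n\cong K(\bar B)[\beta-2\delta]_{m_2}.$$

Choose $x\in X(K)$ with $\alpha(x)=\delta$. Translation by $\pi(x)$ identifies the last field with $K(\bar B)[\beta]_{m_2}$. By (1), this is rational over $K(B)$. Finally, $B$ is a Weil restriction of a one-dimensional torus, so it is $K$-rational. ∎

## 5. From configurations to smaller matrices

**Proposition 5.1.** *Let $n=ab$, with $a,b\ge2$ coprime. Some rational extension of $\langle Y_a\times Y_b\rangle$, of transcendence degree at most $n^2+1$ over $F$, is rational over $Z_a\cdot Z_b$.*

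*Proof.* The statement is symmetric, so assume $a<b$. Let $K=Z_a$. Let $\mathcal A$ be the generic division algebra of degree $a$ over $K$, and let $P$ and $P'$ be the Severi–Brauer varieties of $\mathcal A$ and $\mathcal A\otimes M_b$.

For a $K$-variety $V$ with a $\mathrm{PGL}_b$-action, put
$$\Phi(V)=K\big((\mathbb A^1\times V)^n\big)^{\mathrm{PGL}_b\times\mathfrak S_n}.$$
Let $\mathrm{Fl}$ be the variety of flags consisting of a line and an $a$-dimensional subspace of $K^b$. We claim that each field in the sequence
$$\langle Y_a\times Y_b\rangle,\qquad\Phi(P\times\mathbb P^{b-1}),\qquad\Phi(P\times\mathrm{Fl}),\qquad\Phi(P')$$
is rational over the preceding one.

*First step.* The field $\Phi(P\times\mathbb P^{b-1})$ is
$$F\big(M_a^2\times\mathbb A^n\times(\mathbb P^{a-1}\times\mathbb P^{b-1})^n\big)^{\mathrm{PGL}_a\times\mathrm{PGL}_b\times\mathfrak S_n}.$$
Apply the no-name lemma to $M_a^2\times\mathbb A^n$.

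*Second step.* The variety $\mathrm{Fl}$ is the Grassmann bundle of $(a-1)$-planes in the tangent bundle of $\mathbb P^{b-1}$. So the generic fiber on the quotients is the Weil restriction of the Grassmannian of a vector space. It is rational.

*Third step.* We first check that $\mathrm{PGL}_b$ acts generically freely on $\mathrm{Gr}(a,b)^n$. Preserving a collection of subspaces is a linear condition on an endomorphism. So it suffices to give $b+1\le n$ subspaces preserved only by scalars, over $\bar K$. Take the $b$ coordinate subspaces indexed by cyclic intervals of length $a$. Their intersections include all coordinate lines, so an endomorphism preserving them is diagonal. One more general subspace forces it to be scalar.

Over $\Psi=\Phi(\mathrm{Gr}(a,b))$ we therefore have a $\mathrm{PGL}_b$-torsor and an extension $E/\Psi$ of degree $n$. The twisted Grassmannian has a tautological $E$-point. Thus the associated algebra has index dividing $\gcd(a,b)=1$ over $E$. The tautological point is then an $a$-dimensional subspace $U\subset E^b$.

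Sending a tensor to its image defines a map $\mathbb P(K^a\otimes K^b)\dashrightarrow\mathrm{Gr}(a,b)$. It twists to a map $P'\dashrightarrow\mathrm{Gr}(a,b)$. Hence $\Phi(P')$ and $\Phi(P\times\mathrm{Fl})$ are the function fields over $\Psi$ of
$$R_{E/\Psi}\,\mathrm{SB}(\mathcal A_E\otimes\operatorname{End}U)
\qquad\text{and}\qquad
R_{E/\Psi}(P_E\times\mathbb P(U)).$$
These are birational to the products of $R_{E/\Psi}P_E$ with affine spaces of dimensions $n(a^2-a)$ and $n(a-1)$. This proves the claim.

Eigenvalues and eigenlines identify $M_n$ birationally and $\mathrm{PGL}_n$-equivariantly with $(\mathbb A^1\times\mathbb P^{n-1})^n/\mathfrak S_n$. After twisting,
$$\Phi(P')=K(\mathcal A\otimes M_b)^{\mathrm{PGL}_b}.$$
As a representation of $\mathrm{PGL}_b$, the space $\mathcal A\otimes M_b$ is a sum of $a^2\ge4$ copies of $M_b$. By the no-name lemma, $\Phi(P')$ is rational over $Z_a\cdot Z_b$. Its transcendence degree over $F$ is
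$$(a^2+1)+n^2-(b^2-1)\le n^2+1.\qquad∎$$

**Proof of Theorem A.** We may assume $s\ge2$. Let $a$ be one of the $q_i$, chosen to be the even one if $n$ is even, and put $b=n/a$. By Proposition 4.2, $Z_n$ is the rational extension of $\langle Y_a\times Y_b\rangle$ of transcendence degree $n^2+1$ over $F$. By Proposition 5.1, it is rational over $Z_a\cdot Z_b$. Apply induction to $b$. ∎

## 6. Proof of Theorem C

We follow the lattice comparison of [BL], using induction from the Sylow normalizer as in [Ben], and keep track of dimensions. From integral representation theory [CR] we use Krull–Schmidt over $\mathbb Z_\ell$, the Green correspondence, and the fact that projective $\mathbb Z_\ell G$-lattices are determined by their characters.

### 6.1. Setup

Let $p\in\{5,7\}$, $G=\mathfrak S_p$ and $k=F(x_1,\dots,x_p)^G$. A $G$-lattice $M$ is the character lattice of a $k$-torus $T_M$. Call $M$ *rational* if $T_M$ is $k$-rational.

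For lattices of rank at most $d$, write $M\sim_dM'$ if
$$T_M\times\mathbb A^{d-\operatorname{rk}M}\quad\text{and}\quad T_{M'}\times\mathbb A^{d-\operatorname{rk}M'}$$
are $k$-birational. This equivalence relation persists when $d$ increases. It implies $M\oplus L\sim_{d+\operatorname{rk}L}M'\oplus L$. Rational direct summands may be deleted from either side.

Induction of lattices corresponds to Weil restriction, and tori of dimension at most two are rational [Vo]. Thus every lattice induced from a lattice of rank at most two is rational.

Let $U=\bigoplus_{i\in\mathbb F_p}\mathbb Ze_i$, and let $A\subset U$ be the sum-zero lattice. Define $C$ by
$$0\to C\to\Lambda^2U\xrightarrow{\ \partial\ }A\to0,\qquad\partial(e_i\wedge e_j)=e_j-e_i.\tag{5}$$
Then $C$ is the character lattice of $\bar B$ for $n=p$. For $x\in A$ we have $\partial((\sum e_i)\wedge x)=px$. So $p$ kills the class of (5).

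Let $P\subset G$ be the group of translations, and let $N=P\rtimes\mathbb F_p^\times$ be its normalizer. Let $N$ act on the rank-two lattice $R=\mathbb Z[\zeta_{p-1}]$ through an isomorphism $\mathbb F_p^\times\cong\langle\zeta_{p-1}\rangle$. Define:

| Lattice | Rank for $p=5$ | Rank for $p=7$ |
|---|---|---|
| $Q=\operatorname{Ind}_N^GR$ | 12 | 240 |
| $\Pi=\operatorname{Ind}_N^GA$ | 24 | 720 |
| $J=\operatorname{Ind}_{\mathbb F_p^\times}^GR$ | 60 | 1680 |

The lattices $Q$, $J$ and $\Lambda^2U$ are rational. So are $A$ and $\Pi$, since $T_A$ is open in a projective space.

Over $P$, the lattice $\Lambda^2U$ is free on the elements $e_0\wedge e_j$ with $1\le j\le(p-1)/2$. The image of $e_0\wedge e_1$ generates $A$. Modifying the other generators to lie in $C$ gives
$$C|_P\cong\mathbb Z\oplus\mathbb Z[P]^{(p-3)/2}.\tag{6}$$

**Lemma 6.1.** *Suppose that $C\oplus C^*\sim_d0$ with $d\ge p^2$. Then the rational extension of $Z_p$ of transcendence degree $d+2p-1$ over $F$ is rational over $F$.*

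*Proof.* The dual of (5) makes $T_{\Lambda^2U}\to T_{A^*}$ a $T_{C^*}$-torsor whose class is killed by $p$. By (6) and Hilbert 90, its generic fiber splits over an extension of degree $(p-1)!$. So the generic fiber is trivial, and $C^*\oplus A^*$ is rational. Therefore
$$C\sim_{d+p-1}C\oplus C^*\oplus A^*\sim_{d+p-1}A^*.$$

By Proposition 4.1 and the no-name lemma, both $Z_p$ and $k(T_C)$ are rational over $\langle\bar B\rangle$. On the other hand, $k(T_{A^*})$ is rational over the field of symmetric functions on $\{t_1\cdots t_p=1\}$. That field is rational over $F$. Since $k$ has transcendence degree $p$, the result follows. ∎

### 6.2. Changing a lattice within its genus

Write $L\vee L'$ if $L\otimes\mathbb Z_\ell\cong L'\otimes\mathbb Z_\ell$ for every prime $\ell$.

**Lemma 6.2.** *Suppose that $L\vee L'$ and that $\Pi$ is a direct summand of $L$. Then $L\sim_{\operatorname{rk}L+g}L'$, where $g=12$ for $p=5$ and $g=142$ for $p=7$.*

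*Proof.* Over $\mathbb C$, the lattice $\Pi$ is induced from any nontrivial character of $P$. It therefore contains every irreducible character except the trivial and sign characters. Add these two rank-one lattices to $L$ and $L'$. We may now assume that every irreducible character occurs in $L$, and must prove the assertion with $g-2$ in place of $g$.

There are rational lattices $M_1,\dots,M_r$, of rank at most $g-2$, whose characters generate the group of virtual characters:

- For $p=5$, take the Young permutation lattices of types $(5),(4,1),(3,2)$, their sign twists, and $\Lambda^2U$.
- For $p=7$, take those of types $(7),(6,1),(5,2),(5,1,1),(4,3),(4,2,1),(3,3,1)$, their sign twists, and $\Lambda^3U$.

Indeed, unitriangularity in Young's rule gives the listed partitions and their conjugates. The exterior power gives the one remaining partition. The largest ranks are $10$ and $140$.

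We have $\operatorname{Aut}_G(L\otimes\mathbb Q)=\prod_\chi\mathrm{GL}_{m_\chi}(\mathbb Q)$, with all $m_\chi>0$. Let $\mathbf A_f$ be the ring of finite adeles of $\mathbb Q$. Then $L'\cong hL$ for some $h\in\prod_\chi\mathrm{GL}_{m_\chi}(\mathbf A_f)$. By strong approximation for special linear groups, the isomorphism class of $hL$ depends only on $\det h=(\det h_\chi)_\chi$. The same holds for any $G$-lattice in place of $L$.

For $u\in\mathbf A_f^\times$, let $u^{[M]}$ be the tuple whose $\chi$-entry is $u$ raised to the multiplicity of $\chi$ in $M$. Write $\det h=\prod_iu_i^{[M_i]}$, and choose $h_i$ with $\det h_i=u_i^{[M_i]}$. Put $L_0=L$ and $L_i=h_iL_{i-1}$, so that $L_r\cong L'$. Comparing determinants gives
$$L_i\oplus M_i\cong L_{i-1}\oplus u_iM_i\cong L_{i-1}\oplus M_i.$$
The last isomorphism holds because $\mathbf A_f^\times=\mathbb Q^\times\widehat{\mathbb Z}^\times$. Thus $L_i\sim_{\operatorname{rk}L+g-2}L_{i-1}$ for every $i$. ∎

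### 6.3. Local structure

*At a prime $\ell\ne p$.* The factor of $\mathbb Z_\ell N$ on which $P$ has no invariants is the skew group ring of the Galois ring extension $\mathbb Z_\ell\otimes\mathbb Z[\zeta_p]$ of $\mathbb Z_\ell$. It is therefore $M_{p-1}(\mathbb Z_\ell)$. Consequently, over $\mathbb Z_\ell N$, the lattice $A$ is projective and $A\otimes R\cong A^2$. This gives
$$\operatorname{Ind}_{\mathbb F_p^\times}^NR=U\otimes R\cong R\oplus A^2.$$
Also, (5) splits at $\ell$, and $A$ and $\Lambda^2U$ are self-dual there. Hence, over $\mathbb Z_\ell G$, the lattice $\Pi$ is projective and
$$J\cong Q\oplus\Pi^2,\qquad\Lambda^2U\cong C\oplus A\cong C^*\oplus A.\tag{7}$$

*At $p$.* Distinct conjugates of $P$ meet trivially. By the Green correspondence, two $\mathbb Z_pG$-lattices with the same character are isomorphic if their restrictions to $N$ agree up to projective summands. By Mackey's formula, $\operatorname{Res}_N\operatorname{Ind}_N^GM$ is the sum of $M$ and a projective lattice.

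Let $\omega:N\to\mathbb F_p^\times\to\mathbb Z_p^\times$ be the Teichmüller character. By (6), $C\otimes\mathbb Z_p$ is, over $N$, the sum of one character of $N/P$ and a projective lattice. That character is determined by
$$\widehat H^0(P,C)\cong\widehat H^{-1}(P,A)\cong\mathbb F_p,$$
where the last map is $e_i-e_j\mapsto i-j$. So it is $\omega$. Up to projective summands, the restrictions to $\mathbb Z_pN$ are therefore
$$C:\ \omega,\qquad C^*:\ \omega^{-1},\qquad Q:\ \omega\oplus\omega^{-1},\qquad\Pi:\ A,\qquad J,\ \Lambda^2U:\ 0.\tag{8}$$

### 6.4. The case $p=5$

By (7) and (8),
$$Q\oplus\Pi^2\oplus(\Lambda^2U)^2\ \vee\ J\oplus A^2\oplus C\oplus C^*.$$
Both sides have rank $80$. Lemma 6.2 gives $C\oplus C^*\sim_{92}0$. Lemma 6.1 then gives rationality in transcendence degree $101=26+75$.

### 6.5. The case $p=7$

We split the analogous relation into two halves, to lower its rank. The group $\mathbb F_7^\times$ is generated by a $6$-cycle, so it lies in a dihedral subgroup $G_0\subset G$ of order $12$. Fix a reflection $\tau\in G_0$. Extend $R$ to $G_0$-lattices $R_\pm$ by letting $\tau$ act as $\pm$ complex conjugation.

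The natural surjection $\operatorname{Ind}_{\mathbb F_7^\times}^{G_0}R\to R_+$ has kernel $R_-$. It is split by $1\mapsto(1+\tau)\otimes\zeta_6$, because $\zeta_6+\bar\zeta_6=1$. The trace form identifies $R_+^*$ with $(\sqrt{-3})^{-1}R_+\cong R_-$. Therefore
$$J=J_+\oplus J_-,\qquad J_\pm=\operatorname{Ind}_{G_0}^GR_\pm,\qquad J_-\cong J_+^*.$$
The lattices $J_\pm$ are rational of rank $840$.

Let $\ell\ne7$. Projective $\mathbb Z_\ell G$-lattices are self-dual, since the characters of $G$ are real. So each indecomposable projective occurs equally often in $J_+\otimes\mathbb Z_\ell$ and $J_-\otimes\mathbb Z_\ell$. By (7) and Krull–Schmidt, there are lattices $W_{\pm,\ell}$ such that, over $\mathbb Z_\ell$,
$$J_\pm\cong\Pi\oplus W_{\pm,\ell},\qquad Q\cong W_{+,\ell}\oplus W_{-,\ell}.$$
At $7$, put $W_{\pm,7}=\operatorname{Ind}_N^G\omega^{\pm1}$. These two lattices are dual, so they have the same character.

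All these local lattices afford half the character of $Q$. This character is realized over $\mathbb Q$, as are all characters of $G$. For $\ell>7$, the character determines the lattice. Hence there are $G$-lattices $W_\pm$, of rank $120$, with completions $W_{\pm,\ell}$.

By construction, together with (7) and (8),
$$\begin{aligned}
W_+\oplus\Pi\oplus\Lambda^2U&\ \vee\ J_+\oplus A\oplus C&&(\text{rank }861),\\
W_-\oplus\Pi\oplus\Lambda^2U&\ \vee\ J_-\oplus A\oplus C^*&&(\text{rank }861),\\
W_+\oplus W_-\oplus\Pi&\ \vee\ Q\oplus\Pi&&(\text{rank }960).
\end{aligned}$$
Lemma 6.2 gives $C\sim_{1003}W_+$, $C^*\sim_{1003}W_-$ and $W_+\oplus W_-\sim_{1102}0$. Thus
$$C\oplus C^*\sim_{1123}W_+\oplus C^*\sim_{1123}W_+\oplus W_-\sim_{1123}0.$$
Lemma 6.1 gives rationality in transcendence degree $1136=50+1086$. This proves Theorem C. ∎

## 7. Proof of Theorem B

Every listed $n$ divides $420$, so Theorem A applies. The factors $Z_2$, $Z_3$ and $Z_4$ are rational by [Pr] and [Fo].

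- For $n=6,12$, there are no other factors.
- For $n=10,15,20,30,60$, the field $Z_n$ is rational over $Z_5$. Since $n^2+1\ge101$, Theorem C shows that it is rational over $F$.
- For $n=42,84$, the field $Z_n$ is rational over $Z_7$. Since $n^2+1\ge1136$, Theorem C applies again.
- For $n=35,70,105,140,210,420$, we have $Z_n\cong(Z_5\cdot Z_7)^{(n^2-75)}$. As $Z_5^{(75)}$ is rational, $Z_n$ is rational over $Z_7$. Since $n^2+1\ge1226>1136$, it is rational over $F$. ∎
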